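\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\def\R{\mathbb{R}}
\def\Sing{\mathrm{Sing}}
\def\Reg{\mathrm{Reg}}
\def\Op{\operatorname{Op}}
\def\WF{\operatorname{WF}}
\def\Re{\operatorname{Re}}
\def\vp{\varphi}
\def\ep{\varepsilon}
\def\E{\mathcal{E}}
\def\X{\mathcal{X}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[The Liv\v{s}ic theorem and spectral rigidity in rank 1]{The Liv\v{s}ic theorem and spectral rigidity for rank 1 manifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a smooth Liv\v{s}ic theorem for geodesic flows over closed rank 1 manifolds of nonpositive curvature in any dimension. A smooth potential is a smooth coboundary if and only if it integrates to zero over all regular closed geodesics and its derivative along every parallel Jacobi field has mean zero. The second condition is superfluous for real analytic metrics, but not in general. We deduce that these manifolds admit no nontrivial isospectral deformation through nonpositively curved metrics. This extends the theorems of Guillemin--Kazhdan and Croke--Sharafutdinov beyond Anosov flows. We also give a criterion for two potentials to have the same equilibrium state.
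\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $n\ge2$ with nonpositive sectional curvature. We write $f_t$ for the geodesic flow on $T^1M$, $X$ for its generator, and $\mu$ for the Liouville probability measure. The singular set $\Sing$ consists of the vectors whose geodesic carries a nonzero parallel orthogonal Jacobi field. We assume that $M$ has rank 1, meaning that the open set $\Reg=T^1M\setminus\Sing$ is nonempty.

Much of the thermodynamic formalism of Anosov flows has been carried over to this setting, by Knieper \cite{Kni} and by Burns, Climenhaga, Fisher, and Thompson \cite{BCFT}. Chen, Kao, and Park \cite{CKP} took it further, to manifolds without focal points. These works show that the regular closed geodesics determine the equilibrium state of a H\"older potential with a pressure gap. Here we ask whether they determine the potential itself, up to a smooth coboundary. For Anosov flows this is the Liv\v{s}ic theorem, which is the link between the thermodynamic formalism and geometric rigidity.

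For a smooth potential $\vp\colon T^1M\to\R$, put $\Phi(v,t)=\int_0^t\vp(f_sv)\,ds$. A \emph{measurable solution} of $Xu=\vp$ is a measurable function $u\colon T^1M\to\R$ with $u\circ f_t-u=\Phi(\cdot,t)$ $\mu$-almost everywhere, for each $t$. We call $\vp$ \emph{balanced} if
\begin{equation}\label{eq:bal}
\lim_{T\to\infty}\frac1T\int_0^T\la\nabla^h\vp(f_tv),J(t)\ra\,dt=0
\end{equation}
for every $v\in\Sing$ and every parallel orthogonal Jacobi field $J$ along $\gamma_v$. Here $\nabla^h$ is the horizontal gradient. For example, a potential that is locally constant near $\Sing$ is balanced.

\begin{thmx}\label{thm:A}
Let $M$ be a closed rank 1 manifold of nonpositive curvature. For a smooth potential $\vp$, the following are equivalent.
\begin{enumerate}
\item The equation $Xu=\vp$ has a solution $u\in C^\infty(T^1M)$.
\item It has a measurable solution $u\in L^1(\mu)$.
\item $\vp$ integrates to zero over every regular closed geodesic, and $\vp$ is balanced.
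\end{enumerate}
If the metric is real analytic, or if the projection of $\Sing$ to $M$ has zero volume, then the requirement that $\vp$ be balanced can be omitted from \textup{(3)}.
\end{thmx}

For Anosov flows, the existence of a H\"older solution is due to Liv\v{s}ic \cite{Liv}, and its smoothness to de la Llave, Marco, and Moriy\'on \cite{LMM}; see \cite{Gui} for a microlocal treatment. For non-uniformly hyperbolic systems, Liv\v{s}ic's argument gives a measurable solution \cite{KM}, with no control near $\Sing$. The solution in Theorem \ref{thm:A} is smooth across $\Sing$, which may have positive entropy and contain flats. For smooth metrics some condition on $\Sing$ is needed; see Remark \ref{rem:sharp}.

We regard a symmetric $m$-tensor as a function on $T^1M$.

\begin{cor}\label{cor:tensor}
If a smooth symmetric $m$-tensor satisfies the conditions of Theorem \ref{thm:A}, then it is the symmetrized covariant derivative of a smooth $(m-1)$-tensor, and is zero if $m=0$. In particular, when the metric is real analytic, the X-ray transform over closed geodesics is injective on divergence-free tensors of every order.
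\end{cor}

Our main application makes no assumption on $\Sing$ and does not require analyticity.

\begin{thmx}\label{thm:B}
Let $g_s$, $s\in(-1,1)$, be a smooth family of nonpositively curved metrics on a closed manifold $M$, with $g_0$ of rank 1. Suppose that all $g_s$ have the same Laplace spectrum, or that they all have the same set of lengths of closed geodesics. Then there is a smooth isotopy $\psi_s$ of $M$ with $\psi_s^*g_s=g_0$.
\end{thmx}

In negative curvature, Theorem \ref{thm:B} is due to Guillemin and Kazhdan \cite{GK} for surfaces and to Croke and Sharafutdinov \cite{CS} in all dimensions. The later results of Paternain, Salo, and Uhlmann \cite{PSU} and of Guillarmou and Lefeuvre \cite{GL} allow the curvature to vanish, but they assume that the flow is Anosov. In our setting this means $\Sing=\emptyset$. For nonpositively curved surfaces, rigidity of the marked length spectrum was proved by two-dimensional methods by Croke, Fathi, and Feldman \cite{CFF}. Theorem \ref{thm:B} applies to manifolds, such as graph manifolds, that carry no Anosov metric at all.

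The last theorem concerns equilibrium states. A H\"older potential with the \emph{pressure gap} $P(\vp)>P(\Sing,\vp)$ has a unique equilibrium state $\mu_\vp$ \cite{BCFT,CKP}.

\begin{thmx}\label{thm:C}
With $M$ as in Theorem \ref{thm:A}, let $\vp$ and $\psi$ be smooth potentials with the pressure gap. Assume that the metric is real analytic or that $\vp-\psi$ is balanced. Then $\mu_\vp=\mu_\psi$ if and only if $\vp-\psi=c+Xu$ for a constant $c$ and a smooth function $u$.
\end{thmx}

By \cite[Theorem B]{BCFT}, the hypotheses hold whenever $\vp$ and $\psi$ are locally constant near $\Sing$.

The proof of Theorem \ref{thm:A} does not differentiate $u$ along stable and unstable leaves. We use the convexity of Jacobi fields to show that the Pestov inequality remains valid for $L^2$ solutions of twisted transport equations. We apply it to $e^{i\tau u}$ and let $\tau\to0$. A single error term survives, and it turns out to be an average of the limits \eqref{eq:bal}.

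Several tools are borrowed. Passing from $u$ to $e^{i\tau u}$ is a classical device \cite{MS}. Our commutator argument is modelled on virial theorems in spectral theory, in particular that of Fr\"ohlich and Merkli \cite{FM}, and on the escape functions of Faure and Sj\"ostrand \cite{FS}. Lefeuvre \cite{Lef} and Rodriguez Hertz, Rodriguez Hertz, and Wu \cite{RRW} recently applied the Guillemin--Kazhdan identity to rough invariant functions on surfaces. The latter authors prove that $\mu$ is ergodic for surfaces, and they announce ergodicity in all dimensions. We need this fact. It is a special case of our main estimate, so we derive it in Corollary \ref{cor:erg}.

The method uses the sign of the curvature, and we do not know whether the results hold without focal points. Also, Theorem \ref{thm:B} concerns deformations: we do not prove local or global rigidity of the marked length spectrum.

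Section \ref{sec:2} collects the geometry that we need, and Section \ref{sec:3} contains the energy estimates. Theorems \ref{thm:A}, \ref{thm:B}, and \ref{thm:C} are proved in Sections \ref{sec:4}, \ref{sec:5}, and \ref{sec:6}.

\section{Geometry}\label{sec:2}

Norms and inner products of functions are those of complex $L^2(\mu)$, and $H^s$ denotes the Sobolev space of order $s$ on $T^1M$.

\subsection{A convex norm on the cotangent bundle}
The orthogonal complement of $X$ in $T_vT^1M$ is identified with the space of orthogonal Jacobi fields $I$ along $\gamma_v$. The horizontal and vertical components of the vector are $I(0)$ and $I'(0)$. For a covector $\xi$ at $v$, there is a unique orthogonal Jacobi field $J_\xi$ such that
\[
\xi(I)=\la J_\xi(0),I'(0)\ra-\la J_\xi'(0),I(0)\ra\quad\text{for all }I.
\]
Thus the vertical part of $\xi$ is $J_\xi(0)$. Its horizontal part vanishes exactly when $\xi(X)=0$ and $J_\xi'(0)=0$. Since the Wronskian is constant, the lifted flow $\hat f_t\xi=\xi\circ df_{-t}$ preserves $\xi(X)$ and replaces $J_\xi$ by $J_\xi(t+\cdot)$. A dot denotes the derivative along $\hat f_t$. Define a smooth Riemannian norm on covectors by
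\[
\rho(\xi)^2=\xi(X)^2+\int_0^1|J_\xi(t)|^2\,dt .
\]

\begin{lem}\label{lem:convex}
Off the zero section, $\ddot\rho\ge0$.
\end{lem}
\begin{proof}
We have $\rho\dot\rho=\int_0^1\la J_\xi,J_\xi'\ra$, so $\dot\rho^2\le\int_0^1|J_\xi'|^2$. Nonpositive curvature gives $\la J_\xi'',J_\xi\ra\ge0$. Hence $\rho\ddot\rho+\dot\rho^2\ge\int_0^1|J_\xi'|^2$.
\end{proof}

\subsection{Spherical harmonics}
We follow \cite{PSU}. The gradient of a function $y$ on $T^1M$ has the components $Xy$, $\nabla^hy$, and $\nabla^vy$, the last two with values in $v^\perp$. We write $Dy=(Xy,\nabla^hy)$ for the full horizontal gradient.

Every distribution has an expansion $y=\sum_{k\ge0}y_k$, where $y_k$ is a spherical harmonic of degree $k$ on each fiber. We have $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. The next proposition comes from the Pestov identity, by discarding the curvature term and using $X\nabla^v=\nabla^vX-\nabla^h$.

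\begin{prop}[{\cite[Propositions 2.2, 3.4 and Lemma 5.1]{PSU}}]\label{prop:pestov}
Let $y$ be smooth, and put $p_k=\|X_+y_k\|^2$ and $q_k=\|X_-y_k\|^2$. Then
\begin{enumerate}
\item $\|\nabla^hy\|^2\le2\Re\la\nabla^vXy,\nabla^hy\ra$;
\item $\|\nabla^hy_k\|^2\le(2k+n-1)p_k-(2k+n-3)q_k$;
\item $q_k\le\big(1+4(k+1)^{-2}\big)p_k$, and $q_0=0$.
\end{enumerate}
\end{prop}

For a distribution $y$ and an integer $l\ge0$, define
\[
\E_l(y)=\sum_{k\ge l}(k+1)^{-2}\|Dy_k\|^2\in[0,\infty].
\]
This is lower semicontinuous under convergence of distributions.

Call a vector field $Y$ on $T^1M$ \emph{basic} if it is the horizontal lift of a smooth vector field on $M$. Its flow maps fibers isometrically to fibers, so $(Yy)_k=Yy_k$. It follows that $\|Dy\|^2=\sum\|Dy_k\|^2$. Since $\sum(k+1)^2\|\psi_k\|^2\le C\|\psi\|_{H^1}^2$, duality also gives
\begin{equation}\label{eq:Y}
\|Yy\|_{H^{-1}}^2\le C_Y\,\E_0(y).
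\end{equation}

\subsection{Holonomy}

\begin{lem}\label{lem:hol}
Let $y$ be a distribution. If $Yy$ is smooth for every basic $Y$, then $y$ is smooth. Moreover, for every distribution $y$,
\[
\Big\|y-\int y\,d\mu\Big\|_{H^{-1}}^2\le C\,\E_0(y).
\]
\end{lem}
\begin{proof}
As $M$ has rank 1, its universal cover is neither a product nor a symmetric space of higher rank. By the theorems of de Rham and Berger--Simons \cite{Sim}, the holonomy group is transitive on the unit sphere. Hence the group $\mathcal P$ generated by the flows of basic fields is transitive on $T^1M$. By the orbit theorem \cite{Sus} and compactness, finitely many fields $\psi_*Y$, with $\psi\in\mathcal P$ and $Y$ basic, span the tangent space at every point.

Let $b_s=\sum_i\|Y_iy\|_{H^s}$, where the $Y_i$ lift a finite family of fields spanning $TM$. Integrating along the flows that make up $\psi$, we get $\|y\circ\psi-y\|_{H^s}\le Cb_s$. Therefore
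\[
\|(\psi_*Y)y\|_{H^{s-1}}\le C\|Y(y\circ\psi)\|_{H^{s-1}}\le Cb_s.
\]
So $\|dy\|_{H^{s-1}}\le Cb_s$, and $\|y-\int y\,d\mu\|_{H^s}\le Cb_s$, for every $s$. Both claims follow, the second by \eqref{eq:Y}.
\end{proof}

\subsection{Regular closed geodesics}
Let $\lambda(v)\ge0$ be the least absolute value of a principal curvature of the two horospheres of $v$. The function $\lambda$ is continuous, and it vanishes along the whole orbit of $v$ if and only if $v\in\Sing$ \cite{BCFT}. Let $\mathcal G(\eta)$ be the set of pairs $(v,t)$ such that
\[
\int_0^r\lambda(f_sv)\,ds\ge\eta r\quad\text{and}\quad\int_0^r\lambda(f_{t-s}v)\,ds\ge\eta r\quad\text{for }0\le r\le t.
\]
We write $B_t(v,\ep)$ for the Bowen ball.

\begin{prop}[{\cite[Sections 4, 7, 8]{BCFT}; see also \cite[Sections 4, 6]{CKP}}]\label{prop:closing}\
\begin{enumerate}
\item For $\vp$ H\"older and $\eta>0$ there are $\ep,C>0$ such that $|\Phi(v,t)-\Phi(w,t)|\le C$ whenever $(v,t)\in\mathcal G(\eta)$ and $w\in B_t(v,\ep)$.
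\item For $\eta,\ep>0$ there is $T_0$ with the following property. If $\lambda(v)\ge\eta$ and $\lambda(f_tv)\ge\eta$, then some $w\in B_t(v,\ep)$ is tangent to a regular closed geodesic with length in $[t,t+T_0]$.
\item There are $\eta,C>0$ with the following property. For $v\in\Sing$ and $t$ large, there is $w$ with $\lambda(w)\ge\eta$ and $\lambda(f_tw)\ge\eta$, such that suitable lifts of $\gamma_v$ and $\gamma_w$ to the universal cover are within distance $C$ at the times $0$ and $t$.
\end{enumerate}
\end{prop}

\section{Energy estimates for square integrable solutions}\label{sec: energy}\label{sec:3}

In this section $V$ is a real smooth function on $T^1M$, and $\X=X-iV$. The operator $\X$ is skew-symmetric. We study functions $w\in L^2$ for which the distribution $\X w$ is smooth.

\subsection{Pseudodifferential operators}
We use the symbol classes $S^j=S^j_{1,0}$ on $T^1M$ and the corresponding operator classes $\Psi^j$ \cite[Section 18.1]{Hor}. Fix a quantization $\Op$ with $\Op(1)=1$ that sends real symbols to symmetric operators. A bounded family $A$ in $\Psi^j$ has \emph{principal symbol} $a$ if $A-\Op(a)$ is bounded in $\Psi^{j-1}$. In that case $[\X,A]$ is bounded in $\Psi^j$ and has principal symbol $\dot a$.

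By the sharp G\aa rding inequality, a bounded family of symmetric operators in $\Psi^1$ with nonnegative principal symbols is uniformly bounded below. A symmetric $A\in\Psi^1$ is essentially self-adjoint, and $e^{itA}$ acts continuously on $C^\infty$ \cite[Section 23.1]{Hor}.

Fix a real function $G$ on $\R$ with $G(0)=1$ whose Fourier transform lies in $C_c^\infty$. Put $\Gamma(x)=\int_0^xG^2$. The functions $\Gamma(x)$, $\Gamma(x)/x$, and $xG(x)$ are bounded.

\begin{lem}\label{lem:comm}
Let $A\in\Psi^{1/2}$ be symmetric, and let $B=[\X,A]$. Then $G(A)$ and $\Gamma(A)$ preserve $C^\infty$, and in the operator norm of $L^2$,
\[
\big\|[\X,\Gamma(A)]-G(A)BG(A)\big\|\le C\,\|[A,[A,B]]\|,
\]
where $C$ depends only on $G$.
\end{lem}
\begin{proof}
Write $G(x)^2=\int e^{itx}k(t)\,dt$ with $k\in C_c^\infty$. Then $\Gamma(x)=\int(it)^{-1}(e^{itx}-1)k(t)\,dt$. This formula and the Fourier representation of $G$ give the first claim. On $C^\infty$ we have
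\[
[\X,\Gamma(A)]=\int k(t)\int_0^1b_t(r)\,dr\,dt,\qquad b_t(r)=e^{irtA}Be^{i(1-r)tA}.
\]
Let $\delta=\|[A,[A,B]]\|$. Since $\|b_t''(r)\|\le t^2\delta$, the trapezoid rule shows that $[\X,\Gamma(A)]$ differs by $O(\delta)$ from
\[
\tfrac12\big(G(A)^2B+BG(A)^2\big)=G(A)BG(A)+\tfrac12[G(A),[G(A),B]].
\]
The last term is also $O(\delta)$, because $\|[e^{isA},[e^{itA},B]]\|\le|st|\,\delta$.
\end{proof}

\subsection{Approximation by smooth functions}
Let $\chi$ be a smooth function on $[0,\infty)$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $R\ge1$ put
\[
\chi_R=\Op\big(\chi(\rho/R)\big),\qquad E_R=[\X,\chi_R].
\]
For each $j\ge0$, the families $R^j(1-\chi_R)$ and $R^jE_R$ are bounded in $\Psi^j$. The principal symbol of $R^jE_R$ is $R^je_R$, where $e_R=\chi'(\rho/R)\dot\rho/R$. In particular, $\chi_R\to1$ and $E_R\to0$ strongly on $L^2$. The key point is that the second convergence has a rate on solutions.

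\begin{prop}\label{prop:virial}
If $w\in L^2$ and $\X w$ is smooth, then $\|E_Rw\|=o(R^{-1/2})$.
\end{prop}
\begin{proof}
Choose a smooth nondecreasing function $\beta$ with $\beta=0$ on $[0,\frac12]$, $\beta=1$ on $[3,\infty)$, and $\beta'>0$ on $[1,2]$. For $\kappa\ge R^2$ define
\[
\omega=(1+\rho/\kappa)^{-1/2},\qquad h=\beta(\rho/R)\,\omega\,\dot\rho,\qquad a=\kappa^{-1/2}h=\frac{\beta(\rho/R)\,\dot\rho}{\sqrt{\kappa+\rho}},
\]
and let $H=\Op(h)$ and $A=\Op(a)$. Uniformly in $R$ and $\kappa$, the operator $H$ is bounded in $\Psi^1$, $RH$ is bounded in $\Psi^2$, and $A$ is bounded in $\Psi^{1/2}$. The constants below do not depend on $R$, $\kappa$, or $w$.

We compute
\[
\dot h=\beta\,\omega\,\ddot\rho+\frac{\beta'\,\omega\,\dot\rho^2}{R}-\frac{\beta\,\omega\,\dot\rho^2}{2(\kappa+\rho)} .
\]
The first term is nonnegative by Lemma \ref{lem:convex}. The second is at least $cRe_R^2$ for some $c>0$. The third, taken with its sign, is at least $-a^2$ where $\rho\ge3R$. Elsewhere it is at least $-CR^2/\kappa\ge-C$. Thus $\dot h+a^2+C-cRe_R^2$ is nonnegative and bounded in $S^1$. The sharp G\aa rding inequality gives
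\begin{equation}\label{eq:garding}
[\X,H]\ge cR\,E_R^*E_R-A^2-C .
\end{equation}

Let $S=\kappa^{1/2}\Gamma(A)$, which is a bounded self-adjoint operator. The family $[A,[A,[\X,H]]]$ is bounded in $\Psi^0$, since each commutator with $A$ lowers the order by $\frac12$. By Lemma \ref{lem:comm},
\[
\big\|[\X,S]-G(A)[\X,H]G(A)\big\|\le C .
\]
For smooth $y$ we have $\la[\X,S]y,y\ra=-2\Re\la S\X y,y\ra$. Applying \eqref{eq:garding} to $G(A)y$ and using $\|AG(A)\|\le C$, we obtain
\begin{equation}\label{eq:virial}
cR\,\|E_RG(A)y\|^2\le C\|y\|^2+2\|S\X y\|\,\|y\|.
\end{equation}
As $r\to\infty$, we have $\chi_rw\to w$ and $\X\chi_rw=\chi_r\X w+E_rw\to\X w$ in $L^2$. So \eqref{eq:virial} also holds for $y=w$.

By the spectral theorem, $\|S\X w\|\le C\|H\X w\|\le CR^{-1}\|\X w\|_{H^2}$. Now fix $R$ and let $\kappa\to\infty$. Then $G(A)\to1$ strongly, because $\|(G(A)-1)y\|\le C\|Ay\|\le C\kappa^{-1/2}\|y\|_{H^1}$ for smooth $y$. Letting $R\to\infty$ afterwards, we find
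\[
\limsup_{R\to\infty}R\,\|E_Rw\|^2\le C\|w\|^2 .
\]
For any smooth $y$, the same bound applies to $w-y$. Its left side is unchanged, since $\|E_Ry\|=O(R^{-1})$. Letting $y\to w$ in $L^2$ completes the proof.
\end{proof}

\begin{cor}\label{cor:approx}
Suppose that $w\in L^2$ and that $F=\X w$ is smooth. Then the smooth functions $y=\chi_Rw$ satisfy, as $R\to\infty$,
\[
\|y-w\|\to0,\qquad\|Xy-Xw\|\to0,\qquad\|Dy\|\,\|\X y-F\|\to0 .
\]
\end{cor}
\begin{proof}
We have $\X y-F=E_Rw-(1-\chi_R)F$, whose norm is $o(R^{-1/2})$. So it suffices to show that $\|\nabla^hy\|^2=O(R)$.

Note that $\|y\|_{H^1}=O(R)$. The family $(1-\chi_{4R})E_R$ is bounded in $\Psi^{-1}$, so $\|E_Rw\|_{H^1}\le CR\|E_Rw\|+C\|w\|$. Hence $\|\X y\|_{H^1}=O(R^{1/2})$. By Proposition \ref{prop:pestov}(1),
\[
\|\nabla^hy\|^2\le\la(Q+Q^*)y,y\ra+2\|\X y\|_{H^1}\|\nabla^hy\|,\qquad Qy=(\nabla^h)^*\nabla^v(iVy).
\]
The second order differential operator $Q$ has a purely imaginary principal symbol. Thus $Q+Q^*$ has order one, and the first term on the right is $O(R)$.
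\end{proof}

\subsection{A weighted Pestov inequality}
Fix an integer $l\ge0$. Let $d_k=e^{-4/(k+1)}$ for $k\ge l$, and $d_k=0$ for all integers $k<l$. Define
\[
\Theta_ly=\sum_k\Big(\sum_{j<k}d_j\Big)y_k,\qquad Ny=\sum_kk\,y_k .
\]

\begin{lem}\label{lem:band}
For smooth $\psi$, the operators $[N,\psi]$ and $[\Theta_l,\psi]$ are bounded on $L^2$, uniformly in $l$. For fixed $l$, the norm of $[\Theta_l-N,\psi]$ on the span of the degrees $\ge k$ tends to $0$ as $k\to\infty$.
\end{lem}
\begin{proof}
Multiplication by $\psi_j$ is a sum of $2j+1$ operators, each of norm at most $\|\psi_j\|_\infty$ and each shifting the degree by a fixed integer in $[-j,j]$. The norms $\|\psi_j\|_\infty$ decay faster than any power of $j$. The claims now follow from $0\le d_k\le1$ and $d_k\to1$.
\end{proof}

\begin{prop}\label{prop:main}
Suppose that $w\in L^2$ and $Xw=iVw+F$ with $F$ smooth. Then, with $C$ depending only on $n$,
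\[
\E_l(w)\le C\Big(|\la[\Theta_l,XV]w,w\ra|+\|Xw\|\,\|[\Theta_l,V]w\|+\sum_{k\ge l}\big(\|(Xw)_k\|^2+(k+1)^2\|F_k\|^2\big)\Big).
\]
Here $XV$ denotes multiplication by the derivative of $V$ along the flow.
\end{prop}
\begin{proof}
Write $\Theta=\Theta_l$ and $L=[\Theta,X]$. Let $y$ be smooth, with $p_k$ and $q_k$ as in Proposition \ref{prop:pestov}. Then
\[
(Ly)_k=d_{k-1}X_+y_{k-1}-d_kX_-y_{k+1},\qquad(Xy)_k=X_+y_{k-1}+X_-y_{k+1}.
\]
With $c_k=\frac12(d_{k-1}+d_k)$, expanding the inner product gives
\begin{equation}\label{eq:sum}
\sum_k(c_{k+1}p_k-c_{k-1}q_k)=\Re\la Ly,Xy\ra+\frac12\sum_{k\ge l}(d_k-d_{k-1})\|(Xy)_k\|^2 .
\end{equation}

We first bound the left side from below. Put $\ep_k=(k+1)^{-2}$ and $t_k=(1+8\ep_k)p_k-q_k$. Clearly $t_k\ge p_k-q_k$, and Proposition \ref{prop:pestov}(3) gives $t_k\ge4\ep_kp_k\ge0$. By Proposition \ref{prop:pestov}(2) and the identity $\|Xy_k\|^2=p_k+q_k$,
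\[
\|Dy_k\|^2\le(2k+n-4)(p_k-q_k)+4p_k\le C(k+1)^2t_k .
\]
The choice of $d_k$ ensures that $c_{k+1}\ge(1+8\ep_k)c_{k-1}$. Hence $c_{k+1}p_k-c_{k-1}q_k\ge c_{k+1}t_k/9$ for all $k$. Since $c_{k+1}\ge e^{-4}$ for $k\ge l$, the left side of \eqref{eq:sum} is at least $\E_l(y)/C$.

On the right side, substitute $Xy=iVy+F+(\X y-F)$ in the inner product. Since $\Theta$ is symmetric and $X$ is skew-symmetric,
\[
\Re\la Ly,iVy\ra=\Re\la Xy,i[\Theta,V]y\ra+\tfrac12\la y,i[\Theta,XV]y\ra .
\]
The formula for $(Ly)_k$ gives
\[
|\la Ly,F\ra|\le C\,\E_l(y)^{1/2}\Big(\sum_{k\ge l}(k+1)^2\|F_k\|^2\Big)^{1/2},\qquad|\la Ly,\X y-F\ra|\le2\|Dy\|\,\|\X y-F\|.
\]
After absorbing the factor $\E_l(y)^{1/2}$, we obtain the claimed inequality for $y$, with the additional term $C\|Dy\|\,\|\X y-F\|$. Take $y=\chi_Rw$ and let $R\to\infty$. Corollary \ref{cor:approx}, Lemma \ref{lem:band}, and the lower semicontinuity of $\E_l$ finish the proof.
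\end{proof}

\begin{cor}\label{cor:erg}
The measure $\mu$ is ergodic.
\end{cor}
\begin{proof}
If $w\in L^2$ and $Xw=0$, then Proposition \ref{prop:main} with $V=F=0$ gives $\E_0(w)=0$. By Lemma \ref{lem:hol}, $w$ is constant.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:4}

Suppose that $\vp=Xu$ with $u$ smooth. Then (2) holds and all periods of $\vp$ vanish. If $\zeta\in T_vT^1M$ corresponds to a parallel Jacobi field $J$, then $df_t\zeta$ has constant length, and
\[
\int_0^T\la\nabla^h\vp(f_tv),J(t)\ra\,dt=du(df_T\zeta)-du(\zeta)
\]
is bounded. So (3) holds as well. It remains to prove the converse implications.

\subsection{A measurable solution}
The following lemma is the usual non-uniform Liv\v{s}ic argument; compare \cite{KM}.

\begin{lem}\label{lem:meas}
If $\vp$ integrates to zero over every regular closed geodesic, then $Xu=\vp$ has a measurable solution.
\end{lem}
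\begin{proof}
Let $E$ be the compact set of vectors $v$ with $\int_0^t\lambda(f_{\pm s}v)\,ds\ge\eta t$ for all $t\ge0$ and both signs. By the ergodic theorem, almost every $v$ with $\lambda(v)>0$ lies in this set for some $\eta>0$. Fix $\eta$ so that $\mu(E)>0$.

If $t\ge0$ and $v,f_tv\in E$, then $(v,t)\in\mathcal G(\eta)$ and $\lambda\ge\eta$ at both ends. Proposition \ref{prop:closing}(1) and (2) then give $|\Phi(v,t)|\le C$. The orbits that meet $E$ have full measure, and on them we define
\[
u(v)=\sup\{-\Phi(v,t):t\in\R,\ f_tv\in E\}.
\]
Any two of the numbers on the right differ by at most $C$, so $u$ is finite. It is Borel because $E$ is compact, and it satisfies $u(f_sv)=u(v)+\Phi(v,s)$.
\end{proof}

\subsection{Concentration on the singular set}
Let $u$ be any measurable solution of $Xu=\vp$. For $0<\tau\le1$ put $z_\tau=e^{i\tau u}-1$. Then $\|z_\tau\|\to0$ as $\tau\to0$, and
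\[
Xz_\tau=i\tau\vp z_\tau+i\tau\vp,\qquad|Xz_\tau|=\tau|\vp|,\qquad|z_\tau|^2=-2\Re z_\tau .
\]
Let $K_l=i[\Theta_l,X\vp]$. Proposition \ref{prop:main}, with $V=\tau\vp$ and $F=i\tau\vp$, gives
\begin{equation}\label{eq:tau}
\tau^{-2}\E_l(z_\tau)\le C\Big(\tau^{-1}|\la K_lz_\tau,z_\tau\ra|+\|z_\tau\|+\sum_{k\ge l}(k+1)^2\|\vp_k\|^2\Big),
\end{equation}
with $C$ independent of $l$ and $\tau$. In particular,
\begin{equation}\label{eq:tau0}
\E_0(z_\tau)\le C\big(\tau\|z_\tau\|^2+\tau^2\big).
\end{equation}

\begin{lem}\label{lem:defect}
Let $\tau_j\to0$ be a sequence for which $\delta_j=\tau_j/\|z_{\tau_j}\|^2$ converges to a finite limit $\delta$. Put $w^j=z_{\tau_j}/\|z_{\tau_j}\|$. Along a subsequence, the following hold.
\begin{enumerate}
\item $|w^j|^2\mu$ converges weakly to a probability measure $\nu$ supported on $\Sing$.
\item $\E_0(\nu)\le C(\delta+\delta^2)$.
\item If $\vp$ is balanced, then $\la K_lw^j,w^j\ra\to0$ for every $l$.
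\end{enumerate}
\end{lem}
\begin{proof}
We have $|w^j|\le(\delta_j\tau_j)^{1/2}|u|\to0$ almost everywhere, so $w^j\to0$ weakly in $L^2$. Along a subsequence, $w^j$ has a microlocal defect measure $\hat\nu$ \cite{Ger}. This is a probability measure on the cosphere bundle of $T^1M$ such that $\la Aw^j,w^j\ra\to\int a\,d\hat\nu$ for every $A\in\Psi^0$ with homogeneous principal symbol $a$. Its projection $\nu$ is the limit of $|w^j|^2\mu$.

Since $\|Xw^j\|\to0$, we have $\la[X,A]w^j,w^j\ra\to0$. So $\hat\nu$ is invariant under the flow induced by $\hat f_t$. By \eqref{eq:tau0}, $\E_0(w^j)\to0$, and by \eqref{eq:Y}, $Yw^j\to0$ in $H^{-1}$ for every basic $Y$. Thus each $\xi$ in the support of $\hat\nu$ has zero horizontal part: $\xi(X)=0$ and $J_\xi'(0)=0$. By invariance, $J_\xi$ is a nonzero parallel Jacobi field. This proves (1).

For (2), we have $\E_0(|z_\tau|^2)=4\E_0(\Re z_\tau)\le4\E_0(z_\tau)$. So \eqref{eq:tau0} gives $\E_0(|w^j|^2)\le C(\delta_j+\delta_j^2)$, and we pass to the limit.

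We turn to (3). For fixed $k$, the components $(w^j)_k$ are bounded in $H^1$ and tend weakly to $0$, so they tend to $0$ in $L^2$. By Lemma \ref{lem:band}, we may therefore replace $K_l$ by $K=i[N,X\vp]$.

On each fiber, $(N+\frac{n-2}2)^2$ differs from the Laplacian by a constant. Hence $N$ is a fiberwise pseudodifferential operator with principal symbol $|J_\xi(0)|$. Accordingly, $K$ is a fiberwise operator of order $0$ with principal symbol
\[
\sigma(\xi)=\la\nabla^vX\vp,J_\xi(0)\ra/|J_\xi(0)| .
\]
Choose $B\in\Psi^0$ that is microlocally $1$ near the support of $\hat\nu$ and microlocally $0$ near $\{J_\xi(0)=0\}$. Then $\|(1-B)w^j\|\to0$. Moreover, $KB$ is an ordinary operator in $\Psi^0$, as in \cite[Theorem 18.1.35]{Hor}. Consequently $\la Kw^j,w^j\ra\to\int\sigma\,d\hat\nu$.

If $J$ is a parallel Jacobi field, then $tJ$ is the Jacobi field of the vertical vector $J(0)$. Differentiating $d\vp$ along its orbit gives
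\[
\la\nabla^vX\vp,J\ra=\la\nabla^h\vp,J\ra+\frac d{dt}\la\nabla^v\vp,J\ra .
\]
If $\vp$ is balanced, the time average of $\sigma$ therefore vanishes along every orbit in the support of $\hat\nu$. So $\int\sigma\,d\hat\nu=0$.
\end{proof}

\begin{lem}\label{lem:thin}
Suppose that the projection of $\Sing$ to $M$ has zero volume, or that the metric is real analytic. Then no probability measure $\nu$ on $\Sing$ has $\E_0(\nu)<\infty$.
\end{lem}
\begin{proof}
Suppose that $\E_0(\nu)<\infty$. The component $\nu_0$ is the density of the projection of $\nu$ to $M$, and its gradient is in $L^2$. So this projection is absolutely continuous. This settles the first case. It also settles the case of analytic surfaces, whose curvature vanishes only on a null set.

Now let the metric be analytic and $n\ge3$. Integrate the Jacobi operator of $\gamma_v$ over $[0,1]$ in a parallel orthonormal frame of $\dot\gamma_v^\perp$. By semidefiniteness and analyticity, the determinant of the result vanishes exactly when $v\in\Sing$. So $\Sing$ is a proper analytic subset.

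We claim that it has codimension at least two. Otherwise, consider the nonempty set $Z$ of points at which its local dimension is $2n-2$. This set is closed and invariant, and it carries a fundamental cycle modulo $2$ \cite{BH}. Since $\pi_1(T^1M)=\pi_1(M)$, the dual class in $H^1(T^1M;\mathbb Z/2)$ vanishes after passing to a cover of $M$ of degree at most two. There the lift of $Z$ bounds, so its complement is disconnected. The components are open and invariant, which contradicts Corollary \ref{cor:erg} for the cover.

Thus $\Sing$ is a countable union of compact subsets of submanifolds of codimension at least two. Each of them has zero capacity: there are smooth functions $\psi\ge0$, equal to $1$ on it, with $\|\psi\|_{H^1}$ arbitrarily small. By Lemma \ref{lem:hol} we have $\nu\in H^{-1}$. Hence $\nu(\Sing)=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:small}
As $\tau\to0$, we have $\|z_\tau\|^2=O(\tau)$. Suppose in addition that $u\in L^1$, or that $\vp$ is balanced, or that $M$ is as in Lemma \ref{lem:thin}. Then
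\begin{equation}\label{eq:small}
\la K_lz_\tau,z_\tau\ra=o(\tau)\quad\text{for every }l.
\end{equation}
\end{prop}
\begin{proof}
If the first claim fails, then Lemma \ref{lem:defect} applies with $\delta=0$. It gives $\E_0(\nu)=0$, so $\nu=\mu$ by Lemma \ref{lem:hol}. This is impossible, because $\nu(\Reg)=0<\mu(\Reg)$.

Next, suppose that $|\la K_lz_{\tau_j},z_{\tau_j}\ra|\ge c\tau_j$ for some $c>0$ and some sequence $\tau_j\to0$. Since $K_l$ is bounded, $\|z_{\tau_j}\|^2$ is then comparable to $\tau_j$. So Lemma \ref{lem:defect} applies along a subsequence. If $\vp$ is balanced, part (3) of that lemma gives a contradiction. If $M$ is as in Lemma \ref{lem:thin}, parts (1) and (2) do. If $u\in L^1$, then dominated convergence gives
\[
\tau^{-1}\|z_\tau\|^2\le\int\min(2|u|,\tau u^2)\,d\mu\to0,
\]
which is again a contradiction.
\end{proof}

\subsection{Smoothness}
Together with Lemma \ref{lem:meas} and Proposition \ref{prop:small}, the next proposition completes the proof of Theorem \ref{thm:A}.

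\begin{prop}\label{prop:smooth}
If \eqref{eq:small} holds, then $u$ agrees almost everywhere with a smooth function. If also $\vp_k=0$ for all $k>m$, then $u_k=0$ for all $k>m$.
\end{prop}
\begin{proof}
By \eqref{eq:tau} and Lemma \ref{lem:hol}, the functions $(i\tau)^{-1}(z_\tau-\int z_\tau\,d\mu)$ are bounded in $H^{-1}$. Let $y$ be a weak limit along a sequence $\tau\to0$. Then $Xy=\vp$. By \eqref{eq:tau} and \eqref{eq:small},
\begin{equation}\label{eq:decay}
\E_l(y)\le C\sum_{k\ge l}(k+1)^2\|\vp_k\|^2\quad\text{for all }l .
\end{equation}
The right side decays faster than any power of $l$. So for basic $Y$, every power of the vertical Laplacian maps $Yy$ into $L^2$. By microlocal elliptic regularity,
\begin{equation}\label{eq:WF}
\WF(Yy)\subset\{\xi:J_\xi(0)=0\}.
\end{equation}

Let $\xi\in\WF(y)$. Since $Xy$ is smooth, $\xi(X)=0$, and so $J_\xi\not\equiv0$. If $J_\xi'(0)\ne0$, then some basic $Y$ is elliptic at $\xi$, and \eqref{eq:WF} forces $J_\xi(0)=0$. The set $\WF(y)$ is invariant under $\hat f_t$, because $y\circ f_t-y$ is smooth. Hence $J_\xi'(t)=0$ whenever $J_\xi(t)\ne0$. It follows that $J_\xi$ is parallel, and in particular $J_\xi(0)\ne0$.

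Since $\WF(Yy)\subset\WF(y)$, comparison with \eqref{eq:WF} shows that $Yy$ is smooth. By Lemma \ref{lem:hol}, $y$ is smooth. The difference $u-y$ is invariant, so it is constant by Corollary \ref{cor:erg}. For the last claim, \eqref{eq:decay} gives $\E_{m+1}(y)=0$, and we apply Lemma \ref{lem:hol} to each $y_k$ with $k>m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tensor}]
By Proposition \ref{prop:smooth}, the smooth solution $u$ has degree at most $m$. Since $X$ reverses parity under $v\mapsto-v$, we may discard the components of $u$ that have the parity of $m$. What remains is a symmetric $(m-1)$-tensor, on which $X$ acts as the symmetrized covariant derivative. Such derivatives are orthogonal to the divergence-free tensors.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $M$ be a surface that contains a flat cylinder $[0,1]\times S^1$, with first coordinate $x$. Take a nonzero $b\in C_c^\infty(0,1)$, and let $\vp=b'(x)$, extended by zero. A regular geodesic that enters the cylinder crosses it with $\dot x$ constant. So $\vp$ integrates to zero over every regular closed geodesic. It is not a smooth coboundary, since it has nonzero integrals over some of the circles $\{x\}\times S^1$. Thus the balance condition cannot simply be dropped. The measurable solution is $u=b(x)/\dot x$, and $\|z_\tau\|^2$ is comparable to $\tau$. So the first claim of Proposition \ref{prop:small} is sharp.
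\end{rem}

\section{Proof of Theorem \ref{thm:B}}\label{sec:5}

The rank depends only on the fundamental group \cite{BE}, so every $g_s$ has rank 1. For a nontrivial $\alpha\in\pi_1(M)$, let $\ell_s(\alpha)$ be the least $g_s$-length of a loop in its free homotopy class. Every closed $g_s$-geodesic in the class has this length.

\subsection{From the Laplace spectrum to lengths}
Closed geodesics may be arbitrarily degenerate in our setting, so we check that no cancellation occurs in the wave trace.

\begin{lem}\label{lem:trace}
In $t>0$, the singular support of $W(t)=\operatorname{tr}\cos(t\sqrt\Delta)$ is exactly the set of lengths of closed geodesics.
\end{lem}
\begin{proof}
Let $\mathsf h_a(r)=r_+^a/a!$ be the usual family of homogeneous distributions on $\R$, so that $\mathsf h_a*\mathsf h_b=\mathsf h_{a+b+1}$. On the universal cover $\widetilde M$, for $t>0$, the kernel of $\cos(t\sqrt\Delta)$ is given by the Hadamard parametrix \cite{Ber}:
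\[
t\sum_{j=0}^{j_0}a_j(x,y)\,\mathsf h_{j-(n+1)/2}\big(t^2-d(x,y)^2\big)+\text{remainder}.
\]
The $a_j$ are smooth and invariant under deck transformations, and $a_0>0$. The remainder has any prescribed finite smoothness if $j_0$ is large.

Let $Z_\alpha$ be the centralizer of $\alpha$. Let $m_{j,\alpha}$ be the image of the measure $a_j(x,\alpha x)\,dx$ on $Z_\alpha\backslash\widetilde M$ under the proper function $d(x,\alpha x)^2$. Up to a term of any prescribed smoothness, $W(t)/t$ is the value at $t^2$ of
\begin{equation}\label{eq:trace}
\sum_{[\alpha]\ne1}\ \sum_{j\le j_0}\mathsf h_{j-(n+1)/2}*m_{j,\alpha},
\end{equation}
where the sum over conjugacy classes is locally finite. The function $d(x,\alpha x)^2$ is smooth and convex, so its only critical value is its minimum $\ell(\alpha)^2$. Hence the terms belonging to $\alpha$ are smooth away from $\ell(\alpha)^2$, and $W$ is smooth away from the lengths.

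Suppose that $W$ is smooth near a length $\ell$. Let $m_j$ be the sum of the $m_{j,\alpha}$ over the classes of length $\ell$, and let $U$ be the corresponding part of \eqref{eq:trace}. For large $j_0$, the distribution $U$ is $C^{n+1}$ near $\ell^2$, and it vanishes to the left of $\ell^2$. So $(\mathsf h_{(n-1)/2}*U)(\ell^2+r)=O(r^{n+1})$ as $r\downarrow0$. On the other hand, $m_0\ge0$ and $|m_j|\le Cm_0$ near $\ell^2$. Therefore
\[
(\mathsf h_{(n-1)/2}*U)(\ell^2+r)=\sum_j(\mathsf h_j*m_j)(\ell^2+r)=(1+O(r))\,m_0([\ell^2,\ell^2+r])\ge cr^n .
\]
The last inequality holds because $d(x,\alpha x)^2$ is locally Lipschitz. This is a contradiction.
\end{proof}

Under either hypothesis of Theorem \ref{thm:B}, the continuous function $s\mapsto\ell_s(\alpha)$ therefore takes values in a fixed countable set. So it is constant for every $\alpha$.

\subsection{The first variation is balanced}
We work at $s=0$; the same argument applies at every parameter. For nonzero $v\in TM$, put $\vp(v)=\partial_s|_{s=0}|v|_{g_s}$. On $T^1M$ this is the $2$-tensor $\frac12\partial_sg_s$. The $g_s$-length of a closed $g_0$-geodesic in the class $\alpha$ is at least $\ell_s(\alpha)=\ell_0(\alpha)$, with equality at $s=0$. So $\vp$ integrates to zero over all closed geodesics.

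\begin{lem}\label{lem:balanced}
The potential $\vp$ is balanced.
\end{lem}
\begin{proof}
Let $v\in\Sing$, and let $\gamma$ be a lift of $\gamma_v$ to $\widetilde M$. Write $d_s$ for the distance of $g_s$ on $\widetilde M$. By Proposition \ref{prop:closing}(3) and (2), for large $T$ there are $x\in\widetilde M$ and $\alpha\in\pi_1(M)$ with
\[
d_0(x,\gamma(0))\le C,\qquad d_0(\alpha x,\gamma(T))\le C,\qquad\ell_0(\alpha)\ge T.
\]
Since $d_s(x,\alpha x)\ge\ell_s(\alpha)=\ell_0(\alpha)$, we obtain, for small $s$,
\begin{equation}\label{eq:dist}
d_s(\gamma(0),\gamma(T))\ge T-C .
\end{equation}

Let $J$ be a unit parallel orthogonal Jacobi field along $\gamma$, and put $c_\delta(t)=\exp_{\gamma(t)}(\delta J(t))$. For fixed $t$, the velocity $c_\delta'(t)$ is a Jacobi field in the variable $\delta$. At $\delta=0$ it equals $\gamma'(t)$ and has zero covariant derivative. The plane spanned by $\gamma'(t)$ and $J(t)$ has zero curvature, so $|c_\delta'(t)|_{g_0}=1+O(\delta^3)$. Uniformly in $t$, for small $s$ and $\delta\ge0$, it follows that
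\[
|c_\delta'(t)|_{g_s}=1+s\vp(f_tv)+s\delta\la\nabla^h\vp(f_tv),J(t)\ra+O(\delta^3+|s|\delta^2+s^2).
\]
By \eqref{eq:dist}, the lower limit as $T\to\infty$ of the average of the left side over $[0,T]$ is at least $1$.

First take $\delta=0$, and let $s\to0$ from both sides. This gives $\Phi(v,T)/T\to0$. Next take $s=\pm\delta^{3/2}$. This gives
\[
\limsup_{T\to\infty}\Big|\frac1T\int_0^T\la\nabla^h\vp(f_tv),J(t)\ra\,dt\Big|\le C\delta^{1/2},
\]
and we let $\delta\to0$.
\end{proof}

\subsection{The isotopy}
By Lemma \ref{lem:balanced} and Corollary \ref{cor:tensor}, for each $s$ there is a smooth vector field $Z_s$ with $\partial_sg_s=\mathcal L_{Z_s}g_s$. The operator $P_sZ=\mathcal L_Zg_s$ has injective symbol. It is also injective: a Killing field defines an odd invariant function on the unit tangent bundle, which vanishes by Corollary \ref{cor:erg}. Thus $Z_s=(P_s^*P_s)^{-1}P_s^*\partial_sg_s$ depends smoothly on $s$. The isotopy $\psi_s$ generated by $-Z_s$ satisfies $\partial_s(\psi_s^*g_s)=0$. This proves Theorem \ref{thm:B}.

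\section{Proof of Theorem \ref{thm:C}}\label{sec:6}

Adding $c+Xu$ to a potential does not change its equilibrium states. Conversely, suppose that $\mu_\vp=\mu_\psi$. Take a regular closed geodesic of length $\ell$, and a tangent vector $v$ to it with $\lambda(v)>0$. If $\eta$ is small, then $(v,k\ell)\in\mathcal G(\eta)$ for all integers $k\ge1$.

In \cite{BCFT}, the measure $\mu_\vp$ is obtained from the criterion of Climenhaga and Thompson, with good collection $\mathcal G(\eta)$ for any sufficiently small $\eta$. It therefore satisfies the lower and upper Gibbs bounds of \cite[Section 4]{CT}. Combined with Proposition \ref{prop:closing}(1), these state that for each small $\ep$ there is $C$ with
\[
C^{-1}\le e^{tP(\vp)-\Phi(w,t)}\,\mu_\vp(B_t(w,\ep))\le C
\]
for all $(w,t)\in\mathcal G(\eta)$ with $t$ large. The same holds for $\psi$.

Apply both estimates to $(v,k\ell)$ and let $k\to\infty$. We find that $\vp-\psi-P(\vp)+P(\psi)$ integrates to zero over the given closed geodesic. By Theorem \ref{thm:A}, this potential is a smooth coboundary. This proves Theorem \ref{thm:C}.

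\begin{thebibliography}{BCFT18}

\bibitem[BE87]{BE} W. Ballmann and P. Eberlein, \emph{Fundamental groups of manifolds of nonpositive curvature}, J. Differential Geom. \textbf{25} (1987), 1--22.

\bibitem[B\'er77]{Ber} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. \textbf{155} (1977), 249--276.

\bibitem[BH61]{BH} A. Borel and A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France \textbf{89} (1961), 461--513.

\bibitem[BCFT18]{BCFT} K. Burns, V. Climenhaga, T. Fisher, and D. J. Thompson, \emph{Unique equilibrium states for geodesic flows in nonpositive curvature}, Geom. Funct. Anal. \textbf{28} (2018), 1209--1259.

\bibitem[CKP19]{CKP} D. Chen, L.-Y. Kao, and K. Park, \emph{Properties of equilibrium states for geodesic flows over manifolds without focal points}, arXiv:1912.07825.

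\bibitem[CT16]{CT} V. Climenhaga and D. J. Thompson, \emph{Unique equilibrium states for flows and homeomorphisms with non-uniform structure}, Adv. Math. \textbf{303} (2016), 745--799.

\bibitem[CFF92]{CFF} C. Croke, A. Fathi, and J. Feldman, \emph{The marked length-spectrum of a surface of nonpositive curvature}, Topology \textbf{31} (1992), 847--855.

\bibitem[CS98]{CS} C. Croke and V. Sharafutdinov, \emph{Spectral rigidity of a compact negatively curved manifold}, Topology \textbf{37} (1998), 1265--1273.

\bibitem[FS11]{FS} F. Faure and J. Sj\"ostrand, \emph{Upper bound on the density of Ruelle resonances for Anosov flows}, Comm. Math. Phys. \textbf{308} (2011), 325--364.

\bibitem[FM04]{FM} J. Fr\"ohlich and M. Merkli, \emph{Another return of ``return to equilibrium''}, Comm. Math. Phys. \textbf{251} (2004), 235--262.

\bibitem[G\'er91]{Ger} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations \textbf{16} (1991), 1761--1794.

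\bibitem[Gui17]{Gui} C. Guillarmou, \emph{Invariant distributions and X-ray transform for Anosov flows}, J. Differential Geom. \textbf{105} (2017), 177--208.

\bibitem[GL19]{GL} C. Guillarmou and T. Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. (2) \textbf{190} (2019), 321--344.

\bibitem[GK80]{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology \textbf{19} (1980), 301--312.

\bibitem[H\"or85]{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem[KM95]{KM} A. Katok and L. Mendoza, \emph{Dynamical systems with nonuniformly hyperbolic behavior}, supplement to A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem[Kni98]{Kni} G. Knieper, \emph{The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds}, Ann. of Math. (2) \textbf{148} (1998), 291--314.

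\bibitem[Lef26]{Lef} T. Lefeuvre, \emph{On the singular set of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.16612.

\bibitem[Liv72]{Liv} A. N. Liv\v{s}ic, \emph{Cohomology of dynamical systems}, Math. USSR Izv. \textbf{6} (1972), 1278--1301.

\bibitem[LMM86]{LMM} R. de la Llave, J. M. Marco, and R. Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Liv\v{s}ic cohomology equation}, Ann. of Math. (2) \textbf{123} (1986), 537--611.

\bibitem[MS80]{MS} C. C. Moore and K. Schmidt, \emph{Coboundaries and homomorphisms for non-singular actions and a problem of H. Helson}, Proc. London Math. Soc. (3) \textbf{40} (1980), 443--475.

\bibitem[PSU15]{PSU} G. P. Paternain, M. Salo, and G. Uhlmann, \emph{Invariant distributions, Beurling transforms and tensor tomography in higher dimensions}, Math. Ann. \textbf{363} (2015), 305--362.

\bibitem[RRW26]{RRW} F. Rodriguez Hertz, J. Rodriguez Hertz, and W. Wu, \emph{Ergodicity of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.27697.

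\bibitem[Sim62]{Sim} J. Simons, \emph{On the transitivity of holonomy systems}, Ann. of Math. (2) \textbf{76} (1962), 213--234.

\bibitem[Sus73]{Sus} H. J. Sussmann, \emph{Orbits of families of vector fields and integrability of distributions}, Trans. Amer. Math. Soc. \textbf{180} (1973), 171--188.

\end{thebibliography}

\end{document}
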